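\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Si}{\mathbb{S}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Convex ancient solutions]{Noncompact convex ancient solutions of the fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a noncompact convex ancient solution of the fractional mean curvature flow either splits off a line or is a translating entire graph. This holds in every dimension and for every order $s\in(0,1)$, with no curvature bound and no noncollapsing assumption. In particular all convex eternal solutions translate, which is false for the classical flow. The proof combines the pointwise $C^{1+s}$-estimate of Julin--La Manna with a fractional version of Hamilton's Harnack inequality to obtain a Liouville theorem for the differentiated equation. We also construct translating graphs in every dimension.
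\end{abstract}

\maketitle

\section{Introduction}

A family of sets $E_t\subset\R^{n+1}$, $n\geq1$, moves by the fractional mean curvature flow of order $s\in(0,1)$ if its outer normal velocity is
\begin{equation}\label{eq:flow}
V_t=-H^s_{E_t}\qquad\text{on }\pa E_t,
\end{equation}
where, in the principal value sense,
\begin{equation}\label{eq:H}
H^s_E(x)=\int_{\R^{n+1}}\frac{\chi_{\R^{n+1}\setminus E}(y)-\chi_E(y)}{|y-x|^{n+1+s}}\,dy .
\end{equation}
A solution is \emph{ancient} if it is defined on an interval $(-\infty,t_*)$, and \emph{eternal} if in addition $t_*=\infty$. It is a \emph{translator} if $E_t=E+tv$ for a fixed vector $v$. Ancient solutions are what one obtains by blowing up a singularity, and the slowly forming singularities give eternal ones.

Level set solutions of \eqref{eq:flow} were constructed in \cite{Imb}, classical solutions for a short time in \cite{JL1}, and the basic evolution equations were derived in \cite{SV}. The flow preserves convexity \cite{CNR} and may form neckpinches even in the plane \cite{CSV1}. For convex sets, its volume preserving version is well understood by the works of Cinti--Sinestrari--Valdinoci \cite{CSV2} and Julin--La Manna \cite{JL}. Much less is known about singularity models, and the lack of a classification is pointed out in \cite{JL}. The available results concern self-similar solutions. Cesaroni and Novaga have studied radially symmetric shrinkers \cite{CN1}, expanding graphs \cite{CN2} and, very recently, the stability of the shrinking sphere and bifurcation from it \cite{CN3}.

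For the classical mean curvature flow the corresponding question has a long history. Hamilton \cite{Ham} deduced from his Harnack inequality that a strictly convex eternal solution translates, provided its mean curvature attains a maximum in space-time. White \cite{Whi} conjectured that convex eternal solutions always translate. Wang \cite{Wan} proved that a convex ancient solution either sweeps out the whole space or stays in a slab. Under a noncollapsing assumption, noncompact strictly convex ancient solutions are translators by Brendle--Choi \cite{BC} in $\R^3$ and by the recent work of Bamler--Lai \cite{BaL} in all dimensions. Without this assumption the conjecture is false: Bourni--Langford--Tinaglia \cite{BLT} found convex eternal solutions in slabs which do not translate.

To our knowledge none of these questions has been answered for \eqref{eq:flow}, in any dimension. Here we show that the fractional flow is more rigid than the classical one. All solutions in this paper are smooth, and nothing is assumed about them at spatial infinity.

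\begin{mtheorem}
Let $n\geq1$ and $s\in(0,1)$, and let $(E_t)_{t<t_*}$ be a convex ancient solution of \eqref{eq:flow} which is not a stationary half-space. Then $\bigcup_{t}E_t=\R^{n+1}$. Moreover, after a rotation, $E_t=M_t\times\R^k$ for some $0\leq k\leq n$, and one of the following holds.
\begin{itemize}
\item[(i)] The sets $M_t\subset\R^{n+1-k}$ are bounded.
\item[(ii)] $M_t=M+tv$ for some $v\neq0$, where $M$ contains no line and is the epigraph, in the direction of $v$, of a convex function defined on all of $v^\perp$.
\end{itemize}
In particular, every convex eternal solution is a translator.
\end{mtheorem}

In the plane, for example, the unbounded convex ancient solutions are half-planes, shrinking strips and translating entire graphs. The theorem does not describe the bounded factors in (i), and we do not study the uniqueness of the translators in (ii). We do show that (ii) occurs.

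\begin{theorem}\label{thm:bowl}
For every $n\geq1$ and $s\in(0,1)$ there is a smooth, convex, radial and nonconstant function $w:\R^n\to\R$ such that $E_t=\{x_{n+1}>w(x')+t\}$ solves \eqref{eq:flow}.
\end{theorem}

On the way to the Main Theorem we obtain the fractional counterpart of Hamilton's inequality. Below $B$ is the second fundamental form and $\pa_t$ is the derivative along the normal trajectories.

\begin{theorem}\label{thm:harnack}
Let $(E_t)_{0<t<t_*}$ be a convex solution of \eqref{eq:flow}, bounded or not. Then $H=H^s_{E_t}$ satisfies, for every tangent vector $\tau$,
\[
\pa_tH+2\la\nabla H,\tau\ra+B(\tau,\tau)+\frac{s}{1+s}\,\frac Ht\geq0 .
\]
\end{theorem}

The proof of the Main Theorem is built on two ideas of Julin--La Manna \cite{JL}. The first is that the curvature of a convex set is the integral of a positive function, so that a bound on it forces $C^{1+s}$-regularity. We use this pointwise: near any boundary point $x$ the set is regular at the scale $r(x)=H(x)^{-1/s}$. Noncollapsing is therefore automatic. The second is to differentiate the equation in a fixed direction, which gives a linear equation with a positive kernel. We apply this to the arrival time $u$ of the flow and get $\Lo(\pa_eu)=0$ for a linear nonlocal operator $\Lo$. If the sets contain a ray with direction $e$, then $\pa_eu\geq0$, and the flow translates precisely when $\pa_eu$ is constant. Hence we need a Liouville theorem for $\Lo$.

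The difficulty is that $r$ may be far smaller near the tip of the set than elsewhere, so that $\Lo$ has no uniform scale. We overcome this with an explicit supersolution. Since $r=|\nabla u|^{1/s}$ is a strictly convex function of solutions of $\Lo f=0$, the quantity $\Lo r$ is positive. It turns out to be large enough to absorb all the errors caused by a spatial cutoff (Proposition \ref{prop:super}).

Some other ingredients have known origins. Deriving Harnack inequalities from a concavity property of the arrival time goes back to Trudinger, see \cite{Wan,BL}. The good behavior of $H^s$ under convex combinations is behind the result of \cite{CNR}, and Proposition \ref{prop:tso} is an estimate in the spirit of Tso \cite{Tso}. The time-dependent barriers in Section \ref{sec:liouville} follow a device of Silvestre \cite{Sil}, and in the Appendix we take convex hulls of subsolutions as in \cite{ALL}.

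Section \ref{sec:prelim} collects the facts on convex sets that we need. Section \ref{sec:concave} contains the proof of Theorem \ref{thm:harnack}. In Section \ref{sec:equation} we derive the linear equation and the supersolution, and in Section \ref{sec:liouville} we prove the Liouville theorem and the Main Theorem. Theorem \ref{thm:bowl}, which is independent of the rest, is proven in the Appendix.

\section{Notation and preliminary results}\label{sec:prelim}

Unless we say otherwise, $C$ and $c$ are positive constants which depend only on $n$ and $s$. We write $H_K=H^s_K$ and
\[
k(x,y)=|y-x|^{-n-1-s},\qquad \varphi(x)=\sqrt{1+|x|^2}.
\]
Convex sets are open, nonempty and different from $\R^{n+1}$, unless they are explicitly taken closed. We often use that a convex set satisfies $\Ha^n(\pa K\cap B_R(x))\leq CR^n$.

\subsection{The curvature of a convex set}

Let $K$ be convex, let $\nu$ be an outer unit normal at $x\in\pa K$, and let $\Pi=\{y:\la y-x,\nu\ra<0\}$. The contributions of $K$ and of its reflection across $\pa\Pi$ cancel in \eqref{eq:H}. Thus
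\begin{equation}\label{eq:positive}
H_K(x)=2\int_{\Pi\setminus K}k(x,y)\,dy=\frac2s\int_{\{\xi\in\Si^n:\la\xi,\nu\ra<0\}}j_{K,x}(\xi)^s\,d\Ha^n_\xi ,
\end{equation}
where $1/j_{K,x}(\xi)=\sup\{\sigma\geq0:x+\sigma\xi\in\overline K\}$; compare \cite{JL,LXYZ}. For nonsmooth $K$ we take \eqref{eq:positive} as the definition of $H_K(x)\in[0,\infty]$. It vanishes only if $K$ is a half-space. It is also monotone: if $K\subset K'$ and the boundaries touch at $x$, then $H_{K'}(x)\leq H_K(x)$. If $K$ is smooth, the divergence theorem in $\Pi\setminus K$ gives
\begin{equation}\label{eq:boundary}
H_K(x)=\frac2s\int_{\pa K}\la y-x,\nu(y)\ra\,k(x,y)\,d\Ha^n_y .
\end{equation}

Let $K=(1-\theta)K_1+\theta K_2$ and $x=(1-\theta)x_1+\theta x_2$, where the points $x_i\in\pa K_i$ have a common normal. Then $1/j_{K,x}\geq(1-\theta)/j_{K_1,x_1}+\theta/j_{K_2,x_2}$. The reverse Minkowski inequality for the exponent $-s$ therefore yields
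\begin{equation}\label{eq:minkowski}
H_K(x)^{-1/s}\geq(1-\theta)H_{K_1}(x_1)^{-1/s}+\theta H_{K_2}(x_2)^{-1/s}.
\end{equation}

The next lemma is the pointwise form of the estimate behind \cite[Proposition 2.3]{JL}.

\begin{lemma}\label{lem:wedge}
Let $K$ be convex and assume $H_K(x)\leq r^{-s}$. Then
\begin{equation}\label{eq:wedge}
\la x-y,\nu\ra\leq Cr^{-s}|y-x|^{1+s}\qquad\text{for all }y\notin K.
\end{equation}
In particular, the normal at $x$ is unique, and there is $c_1=c_1(n,s)\in(0,\frac12)$ such that
\begin{equation}\label{eq:ball}
B_{c_1r}(x-2c_1r\nu)\subset K\qquad\text{and}\qquad\Ha^n(\pa K\cap B_\ell(x))\geq c\,\ell^n\quad\text{for }\ell\leq c_1r .
\end{equation}
\end{lemma}

\begin{proof}
We may take $x=0$, $\nu=-e_{n+1}$ and $y_{n+1}>0$. The cylinder
\[
Z=\{z:|z'-y'|<|y|,\ 0<z_{n+1}<2y_{n+1}\}
\]
lies in $\Pi\cap B_{3|y|}$ and is symmetric about the point $y$. Since $K$ lies on one side of a hyperplane through $y$, at least half of $Z$ is outside $K$. By \eqref{eq:positive},
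\[
r^{-s}\geq|Z|(3|y|)^{-n-1-s}=c\,y_{n+1}|y|^{-1-s},
\]
which is \eqref{eq:wedge}. Consequently, for $c_1$ small, $K$ contains the truncated cone $\{0<|y|\leq3c_1r,\ y_{n+1}\geq|y|/3\}$. This cone contains the ball in \eqref{eq:ball}. It also contains the disc $\{|y'|\leq\ell/2,\ y_{n+1}=\ell/2\}$, so the projection of $\pa K\cap B_\ell$ to $\pa\Pi$ covers a disc of radius $\ell/2$.
\end{proof}

\subsection{Convex solutions}\label{sec:solutions}

A \emph{convex solution} on an open interval $I$ is a family of convex sets with the following properties. The set $\{(x,t):x\in E_t\}$ is open in $\R^{n+1}\times I$, its relative boundary is a smooth hypersurface transversal to the time slices, and \eqref{eq:flow} holds pointwise. Since $H\geq0$, the sets decrease in time.

Balls shrink self-similarly, and $B_\rho$ disappears after the time $c_0\rho^{1+s}$, where $c_0=c_0(n,s)$. By the monotonicity of $H$ and the usual touching argument, a shrinking ball which starts inside a solution remains inside it. Likewise a bounded solution remains inside a shrinking ball, and so it cannot be eternal.

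The recession cone $\Gamma=\{e:E_t+e\subset E_t\}$ does not depend on $t$. Indeed, it cannot increase in time. To see that it does not decrease, fix $t_1\in I$ and a ball $B_\rho(z)\subset E_{t_1}$. If $e$ is in the recession cone at a time $t<t_1$, then $B_\rho(z+\sigma e)\subset E_t$ for all $\sigma\geq0$. Hence the ray $\{z+\sigma e\}$ stays in the solution for the time $c_0\rho^{1+s}$, and finitely many such steps reach $t_1$.

In particular, after a rotation $E_t=M_t\times\R^k$, where $M_t$ contains no line. By Fubini's theorem $M_t$ solves \eqref{eq:flow} in $\R^{n+1-k}$, up to a linear change of time. If $k=n$, then $E_t$ is a stationary half-space or a slab $\{|x_1-a|^{1+s}<C(t_0-t)\}$. For these, the Main Theorem and Theorem \ref{thm:harnack} are obvious. Both statements also pass from $M_t$ to $M_t\times\R^k$. \emph{We therefore assume from now on that $E_t$ contains no line.}

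Then $H>0$, and we define the arrival time
\[
u(x)=\sup\{t\in I:x\in E_t\}\qquad\text{for }x\in\Omega=\bigcup_{t\in I}E_t .
\]
We have $E_t=\{u>t\}$. In the set $\{u<t_*\}$, where $t_*=\sup I$, the function $u$ is smooth. There we write $H(x)$ and $\nu(x)$ for the curvature and the normal of the level set through $x$, and \eqref{eq:flow} becomes
\begin{equation}\label{eq:arrival}
\nabla u=-\frac{\nu}{H}.
\end{equation}

\section{Concavity of the arrival time}\label{sec:concave}

By \eqref{eq:minkowski}, a Minkowski combination of two solutions is an inner barrier. As the sets may be unbounded and we have no curvature bound, we first make this barrier bounded by a projective map.

\begin{lemma}\label{lem:comparison}
Let $(K_t)$ be either the solution $(E_t)$ itself or a shrinking ball. Let $\theta\in(0,1)$ and $a_1,a_2>0$, and define $a_3$ by
\[
a_3^{\frac1{1+s}}=(1-\theta)a_1^{\frac1{1+s}}+\theta a_2^{\frac1{1+s}}.
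\]
If $(1-\theta)E_{t_1}+\theta K_{t_2}\subset E_{t_3}$, then
\[
(1-\theta)E_{t_1+a_1}+\theta K_{t_2+a_2}\subset E_{t_3+a_3},
\]
provided that all these sets are defined.
\end{lemma}

\begin{proof}
Fix $0<a<a_3$ and set, for $\tau\in[0,1]$,
\[
F_\tau=(1-\theta)\overline E_{t_1+a_1\tau}+\theta\overline K_{t_2+a_2\tau},\qquad G_\tau=E_{t_3+a\tau}.
\]
It is enough to show that $F_1\subset\overline G_1$ and then let $a\to a_3$. Choose the origin and $\rho>0$ so that $B_{2\rho}\subset G_1$. Since $\Gamma$ contains no line, there is a unit vector $\omega$ with $\la\cdot,\omega\ra>0$ on $\Gamma\setminus\{0\}$. This linear function is coercive on all the sets above. Hence $\{(X,\tau):X\in F_\tau\}$ is closed, and there are $b,c_2>0$ such that
\[
l(X):=\la X,\omega\ra+b\geq c_2(1+|X|)\qquad\text{on }\overline G_0\supset F_\tau .
\]
In this proof $C$ may depend also on $c_2$ and $a_3$. We will choose $\eps$ small, then $A$ large, and then $\kappa_0$ small. Define
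\[
\Phi_\tau(X)=\frac XD,\qquad D=1+\eps+\kappa\,l(X),\qquad\kappa=\kappa_0e^{A\tau},\qquad\delta(\tau)=\frac{\eps\rho}4(2-\tau).
\]
We claim that
\begin{equation}\label{eq:claim}
\dist\big(\Phi_\tau(X),\R^{n+1}\setminus G_\tau\big)>\delta(\tau)\qquad\text{for all }X\in F_\tau,\ \tau\in[0,1].
\end{equation}
The lemma follows from this by letting $\kappa_0\to0$ and then $\eps\to0$.

The claim holds at $\tau=0$, because $X/D+(1-1/D)B_{2\rho}\subset G_0$ and $1-1/D\geq\eps/2$. It also holds for all large $|X|$, uniformly in $\tau$, because $\dist(\Phi_\tau(X),\Gamma)\to0$ as $|X|\to\infty$ and $\Gamma+B_{2\rho}\subset G_\tau$. If it fails, there is thus a first time $\tau>0$ and a point $X\in F_\tau$ at which equality holds. Write $x=\Phi_\tau(X)$, and let $y=x+\delta(\tau)\nu\in\pa G_\tau$ be a nearest boundary point, so that $\nu$ is the normal at $y$.

The set $\Phi_\tau(F_\tau)$ is convex, and its translate by $\delta(\tau)\nu$ touches $\pa G_\tau$ from inside at $y$. So does the ball $B_{\delta(\tau)}(x)$. Therefore
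\begin{equation}\label{eq:touch}
H_{G_\tau}(y)\leq\min\big\{H_{\Phi_\tau(F_\tau)}(x),\ C(\eps\rho)^{-s}\big\}.
\end{equation}
The matrix $J=\nabla\Phi_\tau(X)=D^{-1}I-\kappa D^{-2}X\otimes\omega$ is invertible, and $J^T\nu$ is an outer normal of $F_\tau$ at $X$. Hence $X=(1-\theta)x_1+\theta x_2$, where $x_1$ and $x_2$ are boundary points of the two summands with this normal. Let $H_1$ and $H_2$ be the curvatures at these points. H\"older's inequality and \eqref{eq:minkowski} give
\begin{equation}\label{eq:holder}
(1-\theta)a_1H_1+\theta a_2H_2\geq a_3\big((1-\theta)H_1^{-1/s}+\theta H_2^{-1/s}\big)^{-s}\geq a_3H_{F_\tau}(X).
\end{equation}
We follow $x_1$ and $x_2$ backwards along their normal trajectories and obtain points $X(\tau')\in F_{\tau'}$. For $\tau'<\tau$ the point $\Phi_{\tau'}(X(\tau'))+\delta(\tau')\nu$ lies in $G_{\tau'}$, and at $\tau'=\tau$ it reaches the boundary. Comparing the normal velocities and using \eqref{eq:holder}, we get
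\begin{equation}\label{eq:speeds}
aH_{G_\tau}(y)\geq\frac{\eps\rho}4+a_3|J^T\nu|\,H_{F_\tau}(X)+A\,\frac{\kappa\,l(X)}D\,\la x,\nu\ra .
\end{equation}
Here $\la x,\nu\ra\geq2\rho-\delta(\tau)\geq\rho$.

If $\kappa\,l(X)\geq\eps$, the last term in \eqref{eq:speeds} is at least $A\eps\rho/3$. This contradicts \eqref{eq:touch} when $A$ is large, independently of $\kappa_0$.

If $\kappa\,l(X)<\eps$, then $|J-I|\leq C\eps$. The identity
\[
\Phi_\tau(X+\sigma\xi)-\Phi_\tau(X)=\frac{\sigma}{1+\sigma\kappa\la\xi,\omega\ra/D}\,J\xi
\]
shows that $j_{\Phi_\tau(F_\tau),x}(J\xi)\leq j_{F_\tau,X}(\xi)+\kappa|\xi|$. By the change of variables $\xi\mapsto J\xi/|J\xi|$ in \eqref{eq:positive},
\[
H_{\Phi_\tau(F_\tau)}(x)\leq(1+C\eps)H_{F_\tau}(X)+C\kappa^s .
\]
We choose $\eps$ so small that $a(1+C\eps)\leq a_3(1-C\eps)$. Then \eqref{eq:touch} and \eqref{eq:speeds} imply $\eps\rho\leq C\kappa^s$, which is false for small $\kappa_0$. This proves \eqref{eq:claim}.
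\end{proof}

We apply the lemma with $K_t=E_t$ and $t_1=t_2=t_3=t_0$. Its hypothesis is then just the convexity of $E_{t_0}$, and we conclude that
\begin{equation}\label{eq:power}
(u-t_0)^{\frac1{1+s}}\quad\text{is concave in }E_{t_0}\text{ for every }t_0\in I .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Letting $t_0\to0$ in \eqref{eq:power} gives $\nabla^2u\leq\frac{s}{1+s}u^{-1}\nabla u\otimes\nabla u$. For $\xi=-H\nu+\tau$ we have by \eqref{eq:arrival}
\[
\la\nabla u,\xi\ra=1,\qquad\la\nabla^2u\,\xi,\xi\ra=-\frac1H\big(\pa_tH+2\la\nabla H,\tau\ra+B(\tau,\tau)\big),
\]
and the claim follows.
\end{proof}

For ancient solutions we need the following consequence.

\begin{proposition}\label{prop:tso}
If the solution is ancient, then $u$ is concave. Moreover, if $B_\rho(z)\subset E_t$, then
\begin{equation}\label{eq:tso}
u(y)+\la\nabla u(y),z-y\ra\geq t+c_0\rho^{1+s}\qquad\text{whenever }u(y)<t_* .
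\end{equation}
\end{proposition}

\begin{proof}
Concavity follows from \eqref{eq:power} as $t_0\to-\infty$. Let $0<a<c_0\rho^{1+s}$. By concavity,
\[
(1-\theta)E_{u(y)-a}+\theta B_\rho(z)\subset E_{(1-\theta)(u(y)-a)+\theta t}.
\]
For small $\theta$ we have $(1-\theta)u(y)+\theta(t+a)<t_*$. We may then use Lemma \ref{lem:comparison} with the shrinking ball and with $a_1=a_2=a_3=a$. This gives
\[
u\big((1-\theta)y+\theta z\big)\geq(1-\theta)u(y)+\theta(t+a).
\]
It remains to differentiate at $\theta=0$ and to let $a\to c_0\rho^{1+s}$.
\end{proof}

\section{Equation for the gradient of the arrival time}\label{sec:equation}

From now on the solution is ancient. We define its \emph{curvature scale} by
\[
r=H^{-1/s}=|\nabla u|^{1/s}.
\]
We call the solution \emph{normalized} if $t_*>0$, $u(0)=0$ and $r(0)\leq1$. This can be arranged at any given boundary point by a translation in space-time and a dilation. If $u$ is normalized, then so is $\rho^{-1-s}u(\rho x)$ for every $\rho\geq1$.

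\begin{lemma}\label{lem:scale}
For $x,y\in\pa E_t$ and $R\geq r(x)$ it holds
\begin{gather}
c\,r(x)\Big(1+\frac{|y-x|}{r(x)}\Big)^{-1/s}\leq r(y)\leq Cr(x)+|y-x|,\label{eq:compare}\\
\int_{\pa E_t\cap B_R(x)}H\,d\Ha^n\leq CR^nH(x).\label{eq:average}
\end{gather}
Moreover $\Omega=\R^{n+1}$. If the solution is normalized, then in $\{u\leq0\}$
\begin{equation}\label{eq:growth}
r^{1+s}\leq C(\varphi+|u|),\qquad|u(x)|\leq r(x)^s|x|,\qquad r\leq C\varphi .
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{eq:tso} with the ball from \eqref{eq:ball}. For any $x,y\in\{u<t_*\}$ this gives
\begin{equation}\label{eq:twopoint}
u(x)-u(y)+c\,r(x)^{1+s}\leq r(y)^s\big(|y-x|+r(x)\big).
\end{equation}
When $u(x)=u(y)$, this is the first inequality in \eqref{eq:compare}. For the second we exchange $x$ and $y$ and find that $r(y)\leq Cr(x)$ whenever $r(y)\geq|y-x|$.

To prove \eqref{eq:average}, let $B_\rho(z)$ be a largest ball in the convex set $K=E_t\cap B_{2R}(x)$. By \eqref{eq:ball} we have $\rho\geq c_1r(x)$. The coarea formula for the distance to $\pa K$ gives $|K|\leq\rho\,\Ha^n(\pa K)\leq C\rho R^n$. For $y\in\pa E_t$, the inequality \eqref{eq:tso} reads $c_0\rho^{1+s}H(y)\leq\la y-z,\nu(y)\ra$. Hence
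\[
c_0\rho^{1+s}\int_{\pa E_t\cap B_R(x)}H\,d\Ha^n\leq\int_{\pa K}\la y-z,\nu_K\ra\,d\Ha^n=(n+1)|K|\leq C\rho R^n,
\]
and \eqref{eq:average} follows.

The first inequality in \eqref{eq:growth} follows from \eqref{eq:twopoint} with $y=0$. The second is a consequence of $u(0)\leq u(x)-\la\nabla u(x),x\ra$, and the two together imply the third. Finally, suppose that $\Omega$ has a boundary point. On the segment from the origin to this point, $u$ tends to $-\infty$. This is impossible, since $|\nabla u|\leq C\varphi^s$ in $\{u\leq0\}$.
\end{proof}

For a smooth function $f$ we define
\begin{equation}\label{eq:L}
\Lo f(x)=H(x)\la\nu(x),\nabla f(x)\ra+\frac2{H(x)}\int_{\pa E_{u(x)}}\big(f(y)-f(x)\big)H(y)\,k(x,y)\,d\Ha^n_y ,
\end{equation}
where the integral is a principal value. By \eqref{eq:average} it converges at infinity when $f$ grows at most linearly. For a $C^1$-function $g$ of one variable we have $\Lo\big(g(u)\big)=-g'(u)$.

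\begin{lemma}\label{lem:linear}
For every $e\in\R^{n+1}$ the function $q=\pa_eu$ satisfies $\Lo q=0$ in $\{u<t_*\}$.
\end{lemma}

\begin{proof}
Fix $x$. The number $H(x+\eps e)$ is the curvature at $x$ of the set
\[
E^\eps=\{y:u(y+\eps e)>u(x+\eps e)\}.
\]
The boundaries of these sets all pass through $x$, and at $\eps=0$ they move with the outer normal velocity $(q(y)-q(x))H(y)$. The first variation formula for \eqref{eq:H}, see \cite{SV} and \cite[Section 3]{JL}, gives
\begin{equation}\label{eq:variation}
\pa_eH(x)=-2\int_{\pa E_{u(x)}}\big(q(y)-q(x)\big)H(y)\,k(x,y)\,d\Ha^n_y .
\end{equation}
The unboundedness of the sets causes no problem here. Indeed, by the coarea formula, \eqref{eq:average} and the perimeter bound, $|(E^\eps\Delta E^0)\cap B_R(x)|\leq C_x|\eps|R^n$ for large $R$. So the complement of $B_R(x)$ contributes at most $C_xR^{-1-s}$ to the difference quotients.

On the other hand, differentiating $H=1/|\nabla u|$ gives $\pa_eH=H^2\la\nu,\nabla q\ra$. Together with \eqref{eq:variation} this is the claim.
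\end{proof}

The following supersolution allows us to localize the equation at any scale.

\begin{proposition}\label{prop:super}
There are constants $A,B>0$, depending only on $n$ and $s$, such that for every normalized solution the function $\Psi=\varphi-Ar+B$ satisfies
\[
\Lo\Psi\leq0\qquad\text{and}\qquad\tfrac12\varphi\leq\Psi\leq\varphi+B\qquad\text{in }\{-1\leq u\leq0\}.
\]
\end{proposition}

\begin{proof}
Fix $x$ with $u(x)\leq0$. We write $r=r(x)$, $p=\nabla u$ and $\Sigma=\pa E_{u(x)}\cap B_{\Lambda r}(x)$, where $\Lambda=\Lambda(n,s)\geq1$ is chosen below. Set
\[
d(y)=\frac{|p(y)-p(x)|}{|p(x)|},\qquad\mathcal D=\int_\Sigma d^2\,k\,d\Ha^n_y,\qquad\mathcal X=\int_\Sigma|y-x|\,d\,k\,d\Ha^n_y .
\]
By \eqref{eq:compare}, the numbers $|p(y)|$ and $|p(x)|$ are comparable for $y\in\Sigma$. Hence on $\Sigma$
\begin{equation}\label{eq:d}
c\leq\frac{H(y)}{H(x)}\leq C,\qquad\Big|\frac{H(y)}{H(x)}-1\Big|+|\nu(y)-\nu(x)|\leq Cd(y).
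\end{equation}
By convexity, the two nonnegative numbers $\la y-x,\nu(y)\ra$ and $\la x-y,\nu(x)\ra$ satisfy
\begin{equation}\label{eq:convex}
\la y-x,\nu(y)\ra+\la x-y,\nu(x)\ra\leq|y-x|\,|\nu(y)-\nu(x)| .
\end{equation}

We first show that
\begin{equation}\label{eq:D}
r^{-s}+\mathcal X\leq Cr\mathcal D .
\end{equation}
In \eqref{eq:boundary}, the complement of $B_{\Lambda r}(x)$ contributes at most $C(\Lambda r)^{-s}$. We fix $\Lambda$ so that this is at most $\frac12r^{-s}$. Then \eqref{eq:d} and \eqref{eq:convex} give $r^{-s}\leq C\mathcal X$. Since $\int_\Sigma|y-x|^2k\,d\Ha^n_y\leq Cr^{1-s}$, the Cauchy--Schwarz inequality yields
\[
\mathcal X^2\leq Cr^{1-s}\mathcal D\leq Cr\mathcal X\mathcal D,
\]
and \eqref{eq:D} follows.

Next we bound $\Lo r$ from below. The curvature scale is $F(p)$, where $F(p)=|p|^{1/s}$. Since $1/s>1$, the function $F$ is strictly convex and has a positive definite Hessian away from the origin. By homogeneity and compactness, the nonnegative quantity
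\[
\mathcal R(y)=F(p(y))-F(p(x))-\la\nabla F(p(x)),p(y)-p(x)\ra
\]
satisfies $\mathcal R\geq c\,r\,d^2$ on $\Sigma$. By Lemma \ref{lem:linear} we have $\Lo p=0$, and therefore
\begin{equation}\label{eq:Lr}
(\Lo r)(x)=\frac2{H(x)}\int_{\pa E_{u(x)}}\mathcal R(y)H(y)\,k\,d\Ha^n_y\geq c\,r\mathcal D .
\end{equation}

We now estimate $\Lo\varphi(x)$. The first term in \eqref{eq:L} is at most $r^{-s}$. Since $\varphi$ is $1$-Lipschitz, \eqref{eq:average} on dyadic annuli shows that the complement of $\Sigma$ contributes at most $Cr^{-s}$. On $\Sigma$ we use that, by \eqref{eq:growth},
\[
|\varphi(y)-\varphi(x)-\la\nabla\varphi(x),y-x\ra|\leq C\frac{|y-x|^2}{\varphi(x)}\leq C\frac{|y-x|^2}{r}.
\]
This remainder contributes at most $Cr^{-s}$. By \eqref{eq:d}, replacing $H(y)/H(x)$ by $1$ in the linear part costs at most $C\mathcal X$. We are left with the vector
\[
Y=\int_\Sigma(y-x)\,k\,d\Ha^n_y .
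\]
Its normal component is bounded by $C\mathcal X$ due to \eqref{eq:convex}. Let $\xi$ be a unit vector orthogonal to $\nu(x)$. The field
\[
y\mapsto k(x,y)\big(\la y-x,\xi\ra\,\nu(x)-\la y-x,\nu(x)\ra\,\xi\big)
\]
is divergence free and tangent to the spheres centered at $x$. Its flux through $\Sigma\setminus B_\eps(x)$ thus vanishes, and we obtain
\[
\la Y,\xi\ra=\int_\Sigma\Big(\la y-x,\xi\ra\big(1-\la\nu(x),\nu(y)\ra\big)+\la y-x,\nu(x)\ra\la\xi,\nu(y)\ra\Big)k\,d\Ha^n_y .
\]
The expression in the brackets is bounded by $2|y-x|\,|\nu(y)-\nu(x)|$, so $|Y|\leq C\mathcal X$. Altogether, by \eqref{eq:D},
\[
|\Lo\varphi(x)|\leq C(r^{-s}+\mathcal X)\leq Cr\mathcal D .
\]

In view of \eqref{eq:Lr} we may now fix $A$ so that $\Lo(\varphi-Ar)\leq0$. In $\{-1\leq u\leq0\}$ we have $r\leq C\varphi^{1/(1+s)}$ by \eqref{eq:growth}, so we may then fix $B$ so that $\Psi\geq\frac12\varphi$.
\end{proof}

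\section{Liouville theorem and the proof of the Main Theorem}\label{sec:liouville}

We use the maximum principle in the following form. Let $v$ be smooth with $\Lo v\geq0$ in $\{t_0\leq u\leq t_1\}$, and let $g\in C^1([t_0,t_1])$. Assume that $v<g(t_0)$ on $\pa E_{t_0}$, and that the set
\[
\{x:t_0\leq u(x)\leq t_1,\ v(x)\geq g(u(x))\}
\]
is bounded and nonempty. Let $x$ minimize $u$ in this set, and let $t=u(x)$. Then $v(x)=g(t)$ and $v\leq g(t)$ on $\pa E_t$. Also $\la\nu,\nabla(v-g(u))\ra\leq0$ at $x$, because $u$ decreases in the direction $\nu$. Hence $\Lo v(x)\geq0$ implies
\begin{equation}\label{eq:max}
g'(t)\leq-\frac2{H(x)}\int_{\pa E_t}\big(g(t)-v(y)\big)H(y)\,k(x,y)\,d\Ha^n_y\leq0 .
\end{equation}
We call $x$ a \emph{first contact point} of $v$ and $g$.

\begin{proposition}\label{prop:harnack}
Let $\gamma\in(0,1)$ and $\eps>0$. There is $C_\eps=C_\eps(n,s,\gamma)$ with the following property. Assume that the solution is normalized, and that $f$ is smooth and satisfies
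\[
\Lo f=0\qquad\text{and}\qquad0\leq f\leq\varphi^\gamma\qquad\text{in }\{-1\leq u\leq0\}.
\]
Then, with $Q=\{|x|\leq1,\ -\frac12\leq u\leq0\}$,
\[
\sup_Qf\leq\eps+C_\eps\inf_Qf .
\]
\end{proposition}

\begin{proof}
Let $\Psi$ be as in Proposition \ref{prop:super} and set $L=B+3$, so that $\Psi\leq L-1$ in $Q$. Let $\eta=\eps/L$, and choose $R\geq2L$ so large that $\varphi^\gamma\leq\frac\eta2\varphi$ outside $B_R$. In this proof the constants may depend also on $\gamma$ and $\eps$. By \eqref{eq:growth},
\begin{equation}\label{eq:bulk}
c\leq H\leq C\qquad\text{in }B_{R+2}\cap\{-1\leq u\leq-\tfrac12\}.
\end{equation}
Fix a cutoff $\zeta\in C_c(B_{R+2})$ with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_{R+1}$. Define
\[
I(t)=\int_{\pa E_t}\zeta fH\,d\Ha^n,\qquad J=\int_{-1}^{-1/2}I(t)\,dt .
\]
The function $I$ is continuous. The claim follows from the two estimates
\begin{equation}\label{eq:two}
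\sup_Qf\leq\eps+CJ\qquad\text{and}\qquad\inf_Qf\geq cJ .
\end{equation}

For the first estimate let $v=f-\eta\Psi$. Then $\Lo v\geq0$, $v\leq0$ outside $B_R$, and $v\leq m_0:=(1+R^2)^{\gamma/2}$. On $[-1,-\frac12]$ we take
\[
g(t)=\eta-m_0(1+2t)+C_*\int_{-1}^tI(\tau)\,d\tau ,
\]
with $C_*$ to be chosen. Note that $g\geq\eta$ and $g(-1)>m_0$. Suppose that there is a first contact point $x$. It lies in $B_R$. In \eqref{eq:max} we keep only the integral over a small ball $B_\ell(x)$, where $k\geq\ell^{-n-1-s}$ and $g(t)-v\geq\eta-f$. By \eqref{eq:ball} and \eqref{eq:bulk} we get
\[
-2m_0+C_*I(t)=g'(t)\leq-c\,\eta\,\ell^{-1-s}+C\ell^{-n-1-s}I(t).
\]
This is impossible if we first choose $\ell$ small and then $C_*$ large. Hence $v<\eta+C_*J$ on $\pa E_{-1/2}$. On $[-\frac12,0]$ we take $g(t)=\eta+C_*J+\sigma(t+\frac12)$ with $\sigma>0$. By \eqref{eq:max} there is again no contact. Letting $\sigma\to0$ gives $f\leq\eta\Psi+\eta+C_*J\leq\eps+C_*J$ in $Q$.

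For the second estimate we may assume $J>0$. Let $\beta>0$ and $v=f+\beta\Psi$, so that $\Lo(-v)\geq0$. Let $g\leq\beta L$ be a $C^1$-function on $[-1,-\frac12]$ with $g(-1)<0$. Since $v\geq\frac\beta2\varphi$, a first contact point of $-v$ and $-g$ lies in $B_R$. We have $k\geq c$ on $B_R\times B_{R+2}$ and $v-g\geq f-\beta L$. Therefore \eqref{eq:max} and \eqref{eq:bulk} give, at the time of contact,
\begin{equation}\label{eq:lower}
g'(t)\geq c_3\big(I(t)-C_3\beta\big)_+=:h(t),
\end{equation}
where $c_3$ and $C_3$ do not depend on $\beta$ or $g$. We choose
\[
\beta=J\min\Big\{\frac1{C_3},\frac{c_3}{2L}\Big\},\qquad\text{so that}\qquad\int_{-1}^{-1/2}h\,dt\geq\frac{c_3J}2\geq\beta L .
\]
For $\sigma>0$ we then take
\[
g(t)=\beta L\,\frac{\int_{-1}^th\,d\tau}{\int_{-1}^{-1/2}h\,d\tau}-\sigma(t+2).
\]
This function satisfies $g'<h$, so \eqref{eq:lower} rules out a contact. On $[-\frac12,0]$ we continue with $g(t)=\beta L-\sigma(t+2)$. Here a contact is ruled out by \eqref{eq:max}, since $(-g)'>0$. Letting $\sigma\to0$ gives $f\geq\beta(L-\Psi)\geq\beta$ in $Q$. This completes the proof of \eqref{eq:two}.
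\end{proof}

\begin{theorem}\label{thm:liouville}
Assume that the solution is normalized. Let $f$ be a smooth function in $\{u\leq0\}$ which is bounded from below and satisfies $\Lo f=0$. If $f\leq C_f\varphi^{\gamma_0}$ for some $C_f$ and some $\gamma_0\in(0,1)$, then $f$ is constant.
\end{theorem}

\begin{proof}
We may assume that $\inf f=0$, and we suppose that $f\not\equiv0$. The sets
\[
Q_\rho=\{|x|\leq\rho,\ -\tfrac12\rho^{1+s}\leq u\leq0\}
\]
increase to $\{u\leq0\}$. Hence $\inf_{Q_\rho}f\to0$ as $\rho\to\infty$, while $m(\rho)=\sup_{Q_\rho}f$ is nondecreasing and eventually positive. Fix $\gamma\in(\gamma_0,1)$. Since $\rho^{-\gamma}m(\rho)$ is bounded for $\rho\geq1$, we may choose $\rho_j\geq j$ at which this function is at least half of its supremum over $[j,\infty)$. Then
\[
m(\lambda\rho_j)\leq2\lambda^\gamma m(\rho_j)\qquad\text{for all }\lambda\geq1 .
\]
Consider the normalized solutions $u_j(x)=\rho_j^{-1-s}u(\rho_jx)$ and the functions
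\[
f_j(x)=\frac{f(\rho_jx)}{4m(\rho_j)},
\]
which solve the corresponding linear equations. If $-1\leq u_j(x)\leq0$, then $\rho_jx\in Q_{2\varphi(x)\rho_j}$, and so $f_j(x)\leq\varphi(x)^\gamma$. Proposition \ref{prop:harnack} with $\eps=\frac18$ now gives
\[
\frac14\leq\frac18+C\,\frac{\inf_{Q_{\rho_j}}f}{m(\rho_j)} .
\]
This is false for large $j$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Section \ref{sec:solutions} we may assume that $E_t$ contains no line. Lemma \ref{lem:scale} shows that the solution sweeps out $\R^{n+1}$. If $\Gamma=\{0\}$, the sets are bounded and we have (i).

Otherwise let $e\in\Gamma$ be a unit vector. Then $\la\nu,e\ra\leq0$, that is, $\pa_eu\geq0$. We normalize the solution at an arbitrary time before $t_*$. By Lemma \ref{lem:linear} and \eqref{eq:growth},
\[
\Lo(\pa_eu)=0\qquad\text{and}\qquad0\leq\pa_eu\leq r^s\leq C\varphi^s\qquad\text{in }\{u\leq0\}.
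\]
Since $s<1$, Theorem \ref{thm:liouville} shows that $\pa_eu$ is constant in $\{u\leq0\}$. The time of normalization was arbitrary, so $\pa_eu$ equals a constant $q\geq0$ in all of $\{u<t_*\}$. If $q=0$, the level sets of $u$ contain lines, which we have excluded. Thus $q>0$, and $u(x+\sigma e)=u(x)+q\sigma$ as long as $u(x)$ and $u(x)+q\sigma$ are less than $t_*$. This means that $E_t=M+tv$ with $v=e/q$. Since the solution sweeps out the space, every line parallel to $e$ meets $M$, and it does so in a half-line. Hence $M$ is the epigraph of an entire convex function, and we have (ii).

Finally, a solution of type (i) cannot be eternal. So a convex eternal solution is either of type (ii) or a stationary half-space, and in both cases it is a translator.
\end{proof}

\appendix
\section{}

Here we prove Theorem \ref{thm:bowl}. We construct expanding solutions in narrow cones by Perron's method and obtain the translator as their limit.

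We need two continuity properties of \eqref{eq:positive}. Let $K_j\to K$ be convex sets converging locally in the Hausdorff sense. Let $x_j\in\pa K_j$ converge to $x$, and let the normals converge as well. By Fatou's lemma,
\begin{equation}\label{eq:lsc}
H_K(x)\leq\liminf_{j\to\infty}H_{K_j}(x_j).
\end{equation}
If each $K_j$ contains a ball of a fixed radius which is tangent at $x_j$, then the contribution of $B_\eta(x_j)$ to \eqref{eq:positive} is $O(\eta^{1-s})$ uniformly in $j$. In this case
\begin{equation}\label{eq:cont}
H_K(x)=\lim_{j\to\infty}H_{K_j}(x_j).
\end{equation}
We call a boundary point \emph{regular} if it has an interior tangent ball. By Alexandrov's theorem on second derivatives, almost every boundary point of a convex set is regular.

\begin{proof}[Proof of Theorem \ref{thm:bowl}]
We write $e=e_{n+1}$.

\emph{Step 1: expanders.} For small $\alpha>0$ let $\Co=\{|x'|<\alpha x_{n+1}\}$. Let $\mathcal S$ be the family of convex sets $K\subset\Co$ which contain a translate of $\Co$ and satisfy
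\begin{equation}\label{eq:sub}
H_K(x)\leq-\la x,\nu\ra\qquad\text{on }\pa K .
\end{equation}
The set $\Co+Le+B_1$ belongs to $\mathcal S$ for large $L$. Indeed, its curvature is at most that of $B_1$, and on its boundary $-\la x,\nu\ra\geq c(\alpha)L-1$.

It is enough to check \eqref{eq:sub} at the extreme points of $\overline K$. To see this, write a boundary point as $x=\sum_i\theta_ix_i+\xi$, a convex combination of extreme points plus a vector $\xi\in\overline\Co$. The points $x_i$ lie in every supporting hyperplane at $x$. By \eqref{eq:minkowski} and monotonicity, $H_K(x)\leq\max_iH_K(x_i)$.

It follows that the convex hull of two members of $\mathcal S$ is again in $\mathcal S$. The union $K^*$ of all members is therefore the limit of an increasing sequence in $\mathcal S$, and $K^*\in\mathcal S$ by \eqref{eq:lsc}. Being the largest member, it is rotationally symmetric.

We claim that $K^*$ satisfies \eqref{eq:sub} with equality at every regular point. Suppose that the inequality is strict at a regular point $x_0$ with normal $\nu_0$. Then $\la x_0,\nu_0\ra\neq0$, so $x_0\notin\pa\Co$. Let $B'$ be an interior tangent ball at $x_0$, and let $B''\subset B'$ be the tangent ball of half the radius. For small $\delta>0$ the convex hull $K^\delta$ of $K^*\cup(B''+\delta\nu_0)$ lies in $\Co$. At those of its extreme points which belong to $\overline{K^*}$, the inequality \eqref{eq:sub} holds by monotonicity. The other extreme points lie on the translated ball and converge to $x_0$ as $\delta\to0$. At these \eqref{eq:sub} holds for small $\delta$ by \eqref{eq:cont}. Thus $K^\delta\in\mathcal S$, which contradicts the maximality of $K^*$.

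\emph{Step 2: the limit $\alpha\to0$.} Let $Le$ be the lowest point of $\overline{K^*}$, so that $H_{K^*}(Le)\leq L$. The ball in \eqref{eq:ball} with $r=L^{-1/s}$ lies in $\Co$. Hence $c_1r\leq\alpha(L+r)$, which shows that $L\to\infty$ as $\alpha\to0$. Let $\lambda=L^{1/s}$ and $K_\alpha=\lambda(K^*-Le)$. Then
\[
H_{K_\alpha}(x)\leq-\la e,\nu\ra-\lambda^{-1-s}\la x,\nu\ra\leq1\qquad\text{on }\pa K_\alpha ,
\]
and the first inequality is an equality at regular points. The sets $K_\alpha$ lie in $\{x_{n+1}>0\}$, have the origin on their boundary, and contain a fixed ball by \eqref{eq:ball}. Along a sequence $\alpha\to0$ they converge to a rotationally symmetric convex set $K$ with $K+e\subset K$. By \eqref{eq:lsc},
\begin{equation}\label{eq:translator}
H_K\leq-\la e,\nu\ra\qquad\text{on }\pa K .
\end{equation}
Equality holds at every regular point $x_0$. Indeed, with $B''$ as above, there are $\delta_\alpha\to0$ such that $B''+\delta_\alpha\nu_0$ touches $\pa K_\alpha$ from inside. The contact points converge to $x_0$, and we may apply \eqref{eq:cont}.

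In particular, $K$ is not a half-space. So $H_K>0$, and by \eqref{eq:translator} no normal is orthogonal to $e$. Therefore $\pa K$ is the graph of a nonconstant radial convex function $w$ on a ball of radius $R\in(0,\infty]$. If $R<\infty$, then $\nabla w$ is unbounded. But then $K$ also lies in a slab, so that $H_K\geq cR^{-s}$, and this contradicts \eqref{eq:translator}. Hence $w$ is entire.

\emph{Step 3: regularity.} Since $H_K\leq1$, the estimate \eqref{eq:wedge} and convexity imply $w\in C^{1+s}_{loc}(\R^n)$, exactly as in \cite[Proposition 2.3]{JL}. Let $G(a)=\int_0^a(1+b^2)^{-\frac{n+1+s}2}\,db$. Integrating in the vertical direction, we find that the curvature of the graph is
\[
\lim_{\eps\to0}\,2\int_{|z|>\eps}G\Big(\frac{w(x'+z)-w(x')}{|z|}\Big)\frac{dz}{|z|^{n+s}} .
\]
By Step 2 it equals $f=(1+|\nabla w|^2)^{-1/2}$ almost everywhere. Pairing $z$ with $-z$ and using convexity, we see that the truncated integrals lie in $[0,1]$. They therefore converge to $f$ also as distributions, that is, the graph has fractional mean curvature $f$ in the weak sense.

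We now use the Schauder theory for this equation \cite{Fal}, see also \cite{BFV}. It states that if a locally Lipschitz graph has weak fractional mean curvature $f\in C^\beta_{loc}$ for some $\beta>0$, then $w\in C^{\beta'}_{loc}$ for all $\beta'<1+s+\beta$. In our case $w\in C^{1+\beta}_{loc}$ implies $f\in C^\beta_{loc}$, so by iteration $w$ is smooth. Then \eqref{eq:translator} is an equality everywhere, which means that $K+te$ solves \eqref{eq:flow}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, \emph{Convex viscosity solutions and state constraints}. J. Math. Pures Appl. \textbf{76} (1997).

\bibitem{BaL} R. Bamler, Y. Lai, \emph{The PDE-ODI principle and cylindrical mean curvature flows}, and \emph{Universality in mean curvature flow neckpinches}. Preprints (2025).

\bibitem{BFV} B. Barrios, A. Figalli, E. Valdinoci, \emph{Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces}. Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{13} (2014).

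\bibitem{BL} T. Bourni, M. Langford, \emph{Differential Harnack inequalities via concavity of the arrival time}. Comm. Anal. Geom. \textbf{31} (2023).

\bibitem{BLT} T. Bourni, M. Langford, G. Tinaglia, \emph{Ancient mean curvature flows out of polytopes}. Geom. Topol. \textbf{26} (2022).

\bibitem{BC} S. Brendle, K. Choi, \emph{Uniqueness of convex ancient solutions to mean curvature flow in $\R^3$}. Invent. Math. \textbf{217} (2019).

\bibitem{CN1} A. Cesaroni, M. Novaga, \emph{Symmetric self-shrinkers for the fractional mean curvature flow}. J. Geom. Anal. \textbf{30} (2020).

\bibitem{CN2} A. Cesaroni, M. Novaga, \emph{Fractional mean curvature flow of Lipschitz graphs}. Manuscripta Math. \textbf{170} (2023).

\bibitem{CN3} A. Cesaroni, M. Novaga, \emph{Stability and bifurcation of shrinking spheres for the fractional mean curvature flow}. arXiv:2611.30246.

\bibitem{CNR} A. Chambolle, M. Novaga, B. Ruffini, \emph{Some results on anisotropic fractional mean curvature flows}. Interfaces Free Bound. \textbf{19} (2017).

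\bibitem{CSV1} E. Cinti, C. Sinestrari, E. Valdinoci, \emph{Neckpinch singularities in fractional mean curvature flows}. Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem{CSV2} E. Cinti, C. Sinestrari, E. Valdinoci, \emph{Convex sets evolving by volume-preserving fractional mean curvature flows}. Anal. PDE \textbf{13} (2020).

\bibitem{Fal} M. M. Fall, \emph{Regularity results for nonlocal equations and applications}. Calc. Var. Partial Differential Equations \textbf{59} (2020).

\bibitem{Ham} R. Hamilton, \emph{Harnack estimate for the mean curvature flow}. J. Differential Geom. \textbf{41} (1995).

\bibitem{Imb} C. Imbert, \emph{Level set approach for fractional mean curvature flows}. Interfaces Free Bound. \textbf{11} (2009).

\bibitem{JL1} V. Julin, D. A. La Manna, \emph{Short time existence of the classical solution to the fractional mean curvature flow}. Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{37} (2020).

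\bibitem{JL} V. Julin, D. A. La Manna, \emph{Convergence of the volume preserving fractional mean curvature flow for convex sets}. arXiv:2307.03912.

\bibitem{LXYZ} E. Lutwak, D. Xi, D. Yang, G. Zhang, \emph{Chord measures in integral geometry and their Minkowski problems}. Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{SV} M. S\'aez, E. Valdinoci, \emph{On the evolution by fractional mean curvature}. Comm. Anal. Geom. \textbf{27} (2019).

\bibitem{Sil} L. Silvestre, \emph{On the differentiability of the solution to the Hamilton--Jacobi equation with critical fractional diffusion}. Adv. Math. \textbf{226} (2011).

\bibitem{Tso} K. Tso, \emph{Deforming a hypersurface by its Gauss--Kronecker curvature}. Comm. Pure Appl. Math. \textbf{38} (1985).

\bibitem{Wan} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}. Ann. of Math. \textbf{173} (2011).

\bibitem{Whi} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}. J. Amer. Math. Soc. \textbf{16} (2003).

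\end{thebibliography}

\end{document}
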